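\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb, enumerate, amsthm}
\usepackage{hyperref}
\usepackage[a4paper,margin=1.1in]{geometry}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\lb}{b^{(2)}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Finf}{\mathrm{F}_\infty}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Infinite-dimensional groups with strong finiteness properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a torsion-free group of type $\Finf$ and infinite cohomological dimension that does not contain Thompson's group $F$. We also embed every finitely generated residually finite group in a residually finite group of type $\FP_\infty$.
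\end{abstract}

\maketitle

\section{Introduction}

In \cite{Pet}, Petrosyan proved fixed-point theorems by computing the equivariant homology of an action in two ways, with coefficients for which the stabilisers contribute nothing in a range of degrees. In this note, we use spectral sequences with similar gaps to establish finiteness properties, and so obtain infinite-dimensional groups of a new kind.

Throughout, $F$ denotes Thompson's group.

\begin{thm}\label{main}
There is a torsion-free group $P$ of type $\Finf$ that has no subgroup isomorphic to $F$ and has nonzero $L^2$-Betti numbers in infinitely many degrees. In particular, $\cd(P)=\infty$.
\end{thm}

Brown and Geoghegan \cite{BG} showed that $F$ is of type $\Finf$, which gave the first torsion-free group of this type with infinite cohomological dimension. Kropholler \cite{Kro} proved that no such group lies in his hierarchy $\mathbf H\mathfrak F$. Many further examples have been found since, but to our knowledge each of them contains $F$. Witzel \cite{Wit} asked for an example that does not; see also \cite{FKLZ}. Theorem \ref{main} answers this question.

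Two recent constructions come close from opposite sides. The torsion-free Tarski monsters of \cite{FFS, Pet} can have infinite dimension and certainly omit $F$, but they are not finitely presented. The universal group of \cite{OAI} is of type $\Finf$, but it contains every finitely presented group, and hence $F$.

Our group has an explicit finite presentation on six generators. It does contain a free abelian group of infinite rank, and we do not know whether this can be avoided.

A group containing $F$ is never residually finite. The next result shows that, for the homological finiteness properties, residual finiteness is no obstacle either.

\begin{thm}\label{rf}
Every finitely generated residually finite group embeds in a residually finite group of type $\FP_\infty$. Moreover, there is a torsion-free residually finite group of type $\FP_\infty$ that has nonzero $L^2$-Betti numbers in infinitely many degrees.
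\end{thm}

Thus a residually finite group of type $\FP_\infty$ need not have finite rational cohomological dimension, and need not lie in $\mathbf H\mathfrak F$. Embedding the first Grigorchuk group shows that it need not be virtually torsion-free. We know of no earlier examples of these phenomena. The groups in Theorem \ref{rf} are not claimed to be finitely presented.

Both proofs rest on an operation $\Theta$ that turns a group of type $\FP_n$ into a $4$-generator group of type $\FP_{n+1}$. A solution of $G\cong\Theta(G)$ is then automatically of type $\FP_\infty$. The two theorems come from the solutions with the fewest and with the most relations. We analyse $\Theta$ by equivariant homology, using two different coefficient modules. Over a product of free modules, stabilisers of type $\FP_n$ leave a gap in the spectral sequence, which isolates the obstruction to being of type $\FP_{n+1}$. Over the von Neumann algebra, a gap forces certain classes to survive, as in \cite{Pet}.

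Several ingredients are classical. We use Higman's rope trick \cite{Hig}, a variant of the embedding of Higman, Neumann and Neumann \cite{HNN}, and ascending HNN extensions in the manner of Grigorchuk \cite{Gri}. The additivity of commuting homomorphisms is modelled on the mitotic groups of \cite{BDH}. The idea of making relators redundant in homology only goes back to Bestvina and Brady \cite{BB}, and Leary \cite{Lea} used it to embed every countable group in a group of type $\FP_2$. Iterating $\Theta$ embeds any finitely presented group in a group of type $\mathrm F_n$. This consequence is already contained in the main theorem of \cite{OAI}. We use nothing from that work, but we have not compared the proofs, and they may overlap at this point.

\section{Background}

\subsection{Homological finiteness properties}
All groups are countable, and $\F(W)$ is the free group on a set $W$. An element that stabilises a cell of a complex is assumed to fix it pointwise.

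A group is of {\it type} $\FP_n$ if the trivial module $\Z$ has a projective resolution that is finitely generated in degrees at most $n$. Type $\FP_1$ means finitely generated, and a finitely presented group of type $\FP_\infty$ is of type $\Finf$ \cite[\S VIII.7]{Brown}. Type $\FP_n$ passes to finite direct products. It also passes to any group acting cocompactly on a contractible complex with cell stabilisers of type $\FP_n$ \cite[Prop.~1.1]{Bro87}.

\begin{prop}[Bieri--Eckmann \cite{BE}]\label{BE}
Let $H$ be a group of type $\FP_n$, where $n\geq1$.
\begin{enumerate}[(i)]
\item The functor $H_q(H;-)$ commutes with direct products for $q<n$.
\item If $H_n(H;\prod_\N\Z H)=0$, then $H$ is of type $\FP_{n+1}$.
\end{enumerate}
\end{prop}

An action of $H$ on a CW-complex $Y$ and an $H$-module $M$ give two spectral sequences with the same abutment \cite[\S VII.7]{Brown}. When $Y$ is contractible, one of them collapses to $H_*(H;M)$, and the other becomes
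\begin{equation}\label{ss}
E^1_{p,q}=\bigoplus_{\sigma\in\Sigma_p}H_q(H_\sigma;M)\Longrightarrow H_{p+q}(H;M),
\end{equation}
where $\Sigma_p$ is a set of orbit representatives of the $p$-cells.

\subsection{$L^2$-Betti numbers}
We write $\lb_q(H)=\dim_{\cN(H)}H_q(H;\cN(H))$ and refer to \cite[Chap.~6]{Luck} for the following facts. The dimension is additive on short exact sequences. If $K\leq H$, then $\dim_{\cN(H)}H_q(K;\cN(H))=\lb_q(K)$. The $L^2$-Betti numbers satisfy the K\"unneth formula, and they are finite for groups of type $\FP_\infty$. For infinite groups $A$ and $B$, one has $\lb_0(A)=0$ and
$$\lb_1(A*B)=1+\lb_1(A)+\lb_1(B).$$
In degrees at least $2$, they are additive under arbitrary free products.

\begin{lem}\label{gap}
Let $H$ act on a contractible CW-complex. Suppose that $\lb_{q-p+1}(H_\sigma)=0$ for every cell $\sigma$ of dimension $p\geq1$. Then $\lb_q(H)\geq\lb_q(H_v)$ for every vertex $v$.
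\end{lem}

\begin{proof}
Take $M=\cN(H)$ in \eqref{ss}. No nonzero differential leaves $E^r_{0,q}$, and those arriving there start at modules of dimension zero. Hence $E^\infty_{0,q}$ and $E^1_{0,q}$ have the same dimension.
\end{proof}

\subsection{Graph products}
Let $L$ be a finite simplicial graph. The {\it graph product} $\Lambda$ of copies of a group $A$ over $L$ is generated by one copy of $A$ for each vertex, subject to the relations that adjacent copies commute.

A {\it syllable} is a nontrivial element of one of these copies. Its {\it type} is the vertex, and its {\it value} is the corresponding element of $A$. Two syllables of a word are {\it joinable} if they have the same type and all syllables between them have types adjacent to it. To join them, we replace the first by their product and delete the second; we delete both if the product is trivial. A word with no joinable pair is {\it reduced}.

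\begin{prop}\label{gp}
The graph product $\Lambda$ has the following properties.
\begin{enumerate}[(i)]
\item Any two reduced words for the same element differ by a permutation of their syllables. If $A$ is torsion-free, then so is $\Lambda$ \cite{Green}.
\item The poset of cosets of the subgroups generated by cliques of $L$, including the empty clique, has contractible realisation, and $\Lambda$ acts on it cocompactly \cite{Davis}.
\item If $A$ is finite and $L$ has no induced $4$-cycle, then $\Lambda$ is hyperbolic \cite{Meier} and acts geometrically on a CAT(0) cube complex \cite{Davis}. Consequently, its quasiconvex subgroups are separable \cite{Agol, HW}.
\end{enumerate}
\end{prop}

\section{Proof of Main Results}

The following theorem collects what we need about the operation $\Theta$. Let $X=\{a,b,a',b'\}$.

\begin{thm}\label{key}
For each finite set $W$, there are a finite subset $R\subset\F(X)$ and a homomorphism $\varphi:\F(W)\to\F(X)$ with the following properties. For any quotient $A=\F(W)/N$, put
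$$\Theta(A)=\F(X)/\nc{R\cup\varphi(N)}.$$
\begin{enumerate}[(i)]
\item The map $\varphi$ induces an embedding $\iota:A\to\Theta(A)$. The group $\Theta(A)$ contains $A\times A$ and a non-abelian free group.
\item If $A$ is torsion-free, or has finite cohomological dimension, then the same holds for $\Theta(A)$.
\item If $A$ is of type $\FP_n$, with $n\geq1$, then $\Theta(A)$ is of type $\FP_{n+1}$.
\item If $N$ is the intersection of a descending sequence of normal subgroups $N_k$, then every nontrivial element of $\Theta(A)$ survives in $\Theta(\F(W)/N_k)$ for large $k$.
\item If $A$ is residually finite, then so is $\Theta(A)$.
\item Let $A$ be infinite and of type $\FP_\infty$. If all its $L^2$-Betti numbers vanish, then $\lb_2(\Theta(A))>0$. If $m$ is the largest integer with $\lb_m(A)>0$, then $\lb_{5m}(\Theta(A))>0$.
\end{enumerate}
\end{thm}

We prove three lemmas first. Fix $n\geq1$, and for a group $H$ set
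$$\Pi(H)=\prod_\N\bigoplus_\N\Z H,\qquad O(H)=H_n(H;\Pi(H)).$$
A homomorphism $f:H\to G$ acts on both the group and the coefficients, giving $f_*:O(H)\to O(G)$. This makes $O$ a functor. We call $f$ {\it null} if $f_*=0$.

Since $O(1)=0$, trivial homomorphisms are null. Since $\prod_\N\Z H$ is a direct summand of $\Pi(H)$, Proposition \ref{BE}(ii) shows that a group of type $\FP_n$ whose identity map is null is of type $\FP_{n+1}$.

\begin{lem}\label{vertex}
Let $H$ act cocompactly on a contractible CW-complex $Y$ with cell stabilisers of type $\FP_n$. If $f:H\to G$ is null on $H_v$ for every $v\in\Sigma_0$, then $f$ is null.
\end{lem}

\begin{proof}
Take $M=\Pi(H)$ in \eqref{ss}. As a module over any subgroup, $M$ is a product of free modules. By Proposition \ref{BE}(i), the rows $0<q<n$ vanish, and the bottom row is $\prod_\N\bigoplus_\N C_*(Y)$. This complex is exact in positive degrees. Hence $O(H)$ is the sum of the images of the groups $H_n(H_v;M)$ with $v\in\Sigma_0$.

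Let $K=H_v$, with inclusion $i:K\to H$. Choose a basis $(c_j)_{j\in\N}$ of $\bigoplus_\N\Z H$ over $\Z K$. Let $\beta$ be the $\Z H$-linear endomorphism of $\bigoplus_\N\Z H$ that sends the $j$-th standard generator to $c_j$. It maps $\bigoplus_\N\Z K$ isomorphically onto $\bigoplus_\N\Z H$. Therefore, the image of $H_n(K;M)$ in $O(H)$ is $\beta_*i_*O(K)$.

Applying $f$ to the matrix of $\beta$ gives a $\Z G$-linear endomorphism $\beta'$ of $\bigoplus_\N\Z G$ with $f\beta=\beta'f$. So $f_*\beta_*i_*=\beta'_*(fi)_*=0$.
\end{proof}

\begin{lem}\label{add}
Let $A$, $A_1$ and $A_2$ be groups of type $\FP_n$.
\begin{enumerate}[(i)]
\item A homomorphism $A_1\times A_2\to G$ that is null on both factors is null.
\item If $f,g:A\to G$ have commuting images, then their pointwise product satisfies $(f\cdot g)_*=f_*+g_*$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H=A_1\times A_2$, with inclusions $i_1,i_2$ and projections $p_1,p_2$. Consider the spectral sequence
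$$E^2_{p,q}=H_p(A_2;H_q(A_1;\Pi(H)))\Longrightarrow H_{p+q}(H;\Pi(H)).$$
By Proposition \ref{BE}(i), the rows $0<q<n$ vanish and $H_0(A_1;\Pi(H))=\Pi(A_2)$. We obtain an exact sequence
$$H_0(A_2;H_n(A_1;\Pi(H)))\longrightarrow O(H)\xrightarrow{\;p_{2*}\;}O(A_2).$$

For an abelian group $V$, let
$$T(V)=H_n\Big(A_1;\prod_\N\bigoplus_\N(\Z A_1\otimes V)\Big).$$
This is an additive functor with $T(\Z)=O(A_1)$ and $T(\Z A_2)=H_n(A_1;\Pi(H))$. The group $A_2$ acts on the latter through left multiplication on $\Z A_2$. If $g_1,\dots,g_r$ generate $A_2$, then the map
$$\Z\oplus(\Z A_2)^r\to\Z A_2,\qquad (k,x_1,\dots,x_r)\mapsto k+\sum_j(g_j-1)x_j,$$
is onto. Its target is free abelian, so it splits, and it stays onto after applying $T$. Hence $O(A_1)$ maps onto the $A_2$-coinvariants of $T(\Z A_2)$. It follows that $\ker p_{2*}\subseteq i_{1*}O(A_1)$.

Given $x\in O(H)$, we may therefore write $x-(i_2p_2)_*x=i_{1*}y$. Applying $p_{1*}$ shows that $y=p_{1*}x$. Thus
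$$\mathrm{id}_{O(H)}=(i_1p_1)_*+(i_2p_2)_*,$$
which proves (i). For (ii), insert this identity between the diagonal $A\to A\times A$ and the homomorphism $(x,y)\mapsto f(x)g(y)$.
\end{proof}

Let $\cK$ be the incidence graph of the projective plane of order $3$. It is bipartite, $4$-regular and of girth $6$, and it has $26$ vertices. Put $\epsilon_v=1$ on one side of the bipartition and $\epsilon_v=-1$ on the other.

Let $\Lambda=\Lambda(A)$ be the graph product of copies of $A$ over the line graph of $\cK$. So there is an embedding $\iota_e:A\to\Lambda$ for each edge $e$ of $\cK$, and two of these have commuting images when the edges are distinct and meet. The line graph has no induced $4$-cycle, and its maximal cliques have four elements. For each vertex $v$ of $\cK$, define a homomorphism
$$\delta_v:A\to\Lambda,\qquad\delta_v(x)=\prod_{e\ni v}\iota_e(x).$$
Let $C=C(A)$ be the subgroup generated by the $\delta_v(A)$.

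\begin{lem}\label{free}
Let $c=\delta_{v_1}(x_1)\cdots\delta_{v_l}(x_l)$, where $x_i\neq1$ and $v_i\neq v_{i+1}$ for all $i$. A reduced word for $c$ has at least $2l$ syllables, and every $x_i$ is the value of one of them. In particular, $C$ is the free product of the $26$ subgroups $\delta_v(A)$.
\end{lem}

\begin{proof}
Expand $c$ into $l$ blocks of four syllables. Call a syllable in block $i$ {\it private} if its type contains neither $v_{i-1}$ nor $v_{i+1}$. Each block has at least two private syllables. Reduce the word by successive joins. It suffices to show that no private syllable ever takes part.

Otherwise, consider the first join involving one, say of type $e$ in block $i$. Its partner has type $e$ and lies in a block $j\neq i$, so $v_j\in e$ and hence $|i-j|\geq2$. Suppose that $j>i$; the other case is symmetric. Two private syllables of block $i+1$ still lie between the pair, so their types both meet $e$. These are distinct edges at $v_{i+1}$, and $v_{i+1}\notin e$. Together with $e$ they form a triangle in $\cK$, which is impossible.
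\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Fix a vertex $v_0$ with $\epsilon_{v_0}=1$. By Lemma \ref{free}, there is a homomorphism $\chi:C\to A$ that is inverse to $\delta_{v_0}$ on $\delta_{v_0}(A)$ and trivial on the other free factors. Let $\iota_0:A\to\Lambda\times A$ be the inclusion of the second factor. Let $\Phi(A)$ be the multiple HNN extension of $\Lambda\times A$ with stable letters $t$ and $t_e$, one for each edge $e$ of $\cK$, and relations
\begin{equation}\label{rope}
tct^{-1}=c\,\iota_0(\chi(c))\quad(c\in C),\qquad t_e\iota_0(x)t_e^{-1}=\iota_e(x)\quad(x\in A).
\end{equation}
It is generated by the finite set $Y$ of symbols $t$, $t_e$, $\iota_0(w)$ and $\iota_e(w)$, where $w\in W$.

Choose elements $u_y\in\F(a,b)$, for $y\in Y$, that freely generate a subgroup $U$. Let $u'_y$ and $U'$ be their copies in $\F(a',b')$. For any quotient $H$ of $\F(Y)$, let
$$r:H*\F(a,b)\to\F(a',b')$$
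be the map that kills $H$ and sends $a,b$ to $a',b'$. It sends $yu_y$ to $u'_y$. So the elements $yu_y$ freely generate a subgroup $D$, and $r$ restricts to an isomorphism $D\to U'$. Using this isomorphism, define
$$\Psi(H)=(H*\F(a,b))*_{D=U'}\F(a',b').$$
This group is generated by $X$, because $y=u'_yu_y^{-1}$.

We claim that $\Psi(\Phi(A))$ has a presentation of the required form. The commutation relations of $\Lambda\times A$ and the relations \eqref{rope} need only be imposed on generators. They then form a finite subset of $\F(Y)$ that does not depend on $N$. The remaining relators of $\Phi(A)$ are the copies $\iota_0(N)$ and $\iota_e(N)$, and the latter follow from the former by \eqref{rope}. Substituting $y=u'_yu_y^{-1}$ turns the finite set into $R$, and turns $\iota_0$ into $\varphi$. Thus $\Theta(A)=\Psi(\Phi(A))$.

Parts (i) and (ii) now follow from Proposition \ref{gp} and the standard properties of HNN extensions and amalgams. For the cohomological dimension, one uses that each step acts on a finite-dimensional contractible complex with stabilisers of bounded dimension.

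\smallskip
(iii) The groups $\Lambda$, $C$ and $\Phi(A)$ are of type $\FP_n$. Regard $\iota_0$, $\iota_e$ and $\delta_v$ as homomorphisms into $\Phi(A)$. By Lemma \ref{add}(ii), we have $\delta_{v*}=\sum_{e\ni v}\iota_{e*}$. Every edge has one endpoint of each sign, so
$$\sum_v\epsilon_v\delta_{v*}=0.$$
Let $\ad_t$ denote conjugation by $t$. By \eqref{rope}, $\ad_t\circ\delta_v=\delta_v$ for $v\neq v_0$, while $\ad_t\circ\delta_{v_0}=\delta_{v_0}\cdot\iota_0$. A second application of Lemma \ref{add}(ii) gives
$$0=(\ad_t)_*\sum_v\epsilon_v\delta_{v*}=\sum_v\epsilon_v\delta_{v*}+\iota_{0*}=\iota_{0*}.$$

So $\iota_0$ is null, and hence so is each of its conjugates $\iota_e$. By Lemma \ref{add}(i), the inclusion of each clique subgroup of $\Lambda$ into $\Phi(A)$ is null. Lemma \ref{vertex}, applied to the complex of Proposition \ref{gp}(ii), shows that the inclusion of $\Lambda$ is null. By Lemma \ref{add}(i) again, so is the inclusion of $\Lambda\times A$.

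Finally, Lemma \ref{vertex}, applied to the Bass--Serre tree, shows that the identity map of $\Phi(A)$ is null. Therefore $\Phi(A)$ is of type $\FP_{n+1}$. Since $D$ is free of finite rank, the same holds for $\Theta(A)$.

\smallskip
(iv) We prove the analogous statement for $\Phi$ and for $\Psi$ separately; the statement for their composite follows. By the normal form theorems for HNN extensions and amalgams, it is enough to check two things for each element of a vertex group. If it is nontrivial, its image must be nontrivial for large $k$. If it lies outside a given edge group, its image must lie outside the corresponding edge group for large $k$.

Write $A_k=\F(W)/N_k$. A reduced word in $\Lambda(A)$ stays reduced in $\Lambda(A_k)$ for large $k$, so nontrivial elements of $\Lambda\times A$ survive. The subgroups $\iota_0(A)$ and $\iota_e(A)$ are images of retractions that are natural in $A$. Membership in them is therefore expressed by an equation, and the failure of an equation persists for large $k$.

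Now let $g\in\Lambda\smallsetminus C$ have a reduced word with $l$ syllables, and let $S\subset A$ be the set of their values. Suppose that $k$ is large and the image of $g$ lies in $C(A_k)$. By Lemma \ref{free}, it equals the image of a product $c$ of at most $l$ elements $\delta_v(x)$ with $x\in S$. There are finitely many such products, and $g^{-1}c\neq1$ for each of them. This is impossible for large $k$, which deals with $C$. The remaining edge group is the graph of $\chi$, and it is dealt with by the same argument and the naturality of $\chi$.

For $\Psi$, nontrivial elements of $H*\F(a,b)$ survive by the normal form for free products. An element $g$ of this group lies in $D$ exactly when $r(g)\in U'$ and $g=(r|_D)^{-1}(r(g))$. The first condition does not depend on $k$, and the second is an equation. The other vertex group does not vary.

\smallskip
(v) By the two statements just proved, it suffices to show that $\Phi(A)$ and $\Psi(H)$ are residually finite when $A$ and $H$ are finite. In each case, we show that every nontrivial element survives in the fundamental group of a finite graph of finite groups. Such a group is virtually free, and so residually finite.

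Let $A$ be finite. By Lemma \ref{free}, $C$ is undistorted in the hyperbolic group $\Lambda$. So $C$ and its finite index subgroup $\ker\chi$ are quasiconvex, and hence separable by Proposition \ref{gp}(iii). The trivial subgroup is also separable. Thus every finite index subgroup of $\Lambda$ contains a finite index normal subgroup $K$ with
$$K\cap C\leq\ker\chi\qquad\text{and}\qquad K\cap\iota_e(A)=1\ \text{ for all }e.$$
For such $K$, the isomorphisms in \eqref{rope} descend to $(\Lambda/K)\times A$. So $\Phi(A)$ maps onto a multiple HNN extension of this finite group. Every edge group is separable in $\Lambda\times A$, being finite or a finite union of cosets of $\ker\chi$. Hence any given nontrivial reduced word stays nontrivial and reduced once $K$ is small enough.

Let $H$ be finite. Both vertex groups of $\Psi(H)$ are virtually free, so their finitely generated subgroups are separable by M.~Hall's theorem. Take any finite index normal subgroups $K$ of $H*\F(a,b)$ and $K'$ of $\F(a',b')$. First shrink $K'$ so that $K'\cap U'\leq r(K\cap D)$, and then replace $K$ by $K\cap r^{-1}(K')$. Now $r(K\cap D)=K'\cap U'$, so $\Psi(H)$ maps onto an amalgam of the two finite quotients. Since $D$ and $U'$ are separable, we conclude as before.

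\smallskip
(vi) The edge group of $\Psi(H)$ is free, so Lemma \ref{gap} gives $\lb_q(\Psi(H))\geq\lb_q(H)$ for $q\geq2$. It is therefore enough to prove both assertions for $\Phi(A)$.

Suppose that all $L^2$-Betti numbers of $A$ vanish. Then so do those of $\Lambda\times A$, while $\lb_1(C)=25$. Apply \eqref{ss} to the Bass--Serre tree of $\Phi(A)$, with coefficients in $\cN(\Phi(A))$. The only term of positive dimension is $E^1_{1,1}$, and we obtain $\lb_2(\Phi(A))=25$.

Suppose instead that $m$ is the largest integer with $\lb_m(A)>0$. Then $m\geq1$. In the complex of Proposition \ref{gp}(ii), the stabiliser of a $p$-simplex is isomorphic to $A^j$ for some $j\leq4-p$. Its $L^2$-Betti numbers vanish above degree $(4-p)m$, and
$$4m-p+1>(4-p)m\qquad\text{for all }p\geq1.$$
By Lemma \ref{gap}, $\lb_{4m}(\Lambda)\geq\lb_{4m}(A^4)>0$, and hence $\lb_{5m}(\Lambda\times A)>0$. The edge groups of $\Phi(A)$ are isomorphic to $A$ or to $C$, so their $L^2$-Betti numbers vanish in degree $5m$. Lemma \ref{gap} now gives $\lb_{5m}(\Phi(A))>0$.
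\end{proof}

\begin{lem}\label{fix}
If $G$ is a quotient of $\F(W)$ with $G\cong\Theta(G)$, then $G$ is of type $\FP_\infty$ and $\lb_q(G)>0$ for infinitely many $q$.
\end{lem}

\begin{proof}
The group $G$ is of type $\FP_1$, so the first claim follows by induction from Theorem \ref{key}(iii). It is infinite by part (i). By part (vi), the set of degrees in which its $L^2$-Betti numbers are nonzero is nonempty and has no largest element.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{key} with $W=X$, so that $\varphi$ is an endomorphism of $\F(X)$. Define
$$N_0=1,\qquad N_{k+1}=\nc{R\cup\varphi(N_k)}.$$
These subgroups form an ascending sequence. Their union $N$ is the normal closure of $\bigcup_{k\geq0}\varphi^k(R)$, and it satisfies $N=\nc{R\cup\varphi(N)}$. So $G=\F(X)/N$ is equal to $\Theta(G)$, and Lemma \ref{fix} applies to it. By Theorem \ref{key}(i), $\varphi$ induces an injective endomorphism of $G$.

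The group $G$ is the direct limit of the groups $G_k=\F(X)/N_k$, and $G_{k+1}=\Theta(G_k)$. By Theorem \ref{key}(ii), each $G_k$ is torsion-free and has finite cohomological dimension. Hence $G$ is torsion-free. Moreover, the inclusion of a finitely presented subgroup into $G$ lifts to some $G_k$, and the lift is injective. So every finitely presented subgroup of $G$ has finite cohomological dimension. In particular, $G$ does not contain $F$.

Now let
$$P=\langle X,s_1,s_2\mid R,\ \ s_ixs_i^{-1}=\varphi(x)\ \ (x\in X,\ i=1,2)\rangle.$$
Each relator $\varphi^k(\rho)$ with $\rho\in R$ holds in $P$, since it equals $s_1^k\rho s_1^{-k}$. Therefore $P$ is the HNN extension of $G$ with two stable letters, both acting by $\varphi$. It acts on a tree with one orbit of vertices and two orbits of edges, and all stabilisers are isomorphic to $G$. So $P$ is torsion-free and of type $\FP_\infty$. Being finitely presented, it is of type $\Finf$.

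Apply \eqref{ss} to this tree with coefficients in $\cN(P)$. The differential $E^1_{1,q}\to E^1_{0,q}$ maps a module of dimension $2\lb_q(G)$ to a module of dimension $\lb_q(G)$, and these numbers are finite. Its kernel survives, so $\lb_{q+1}(P)\geq\lb_q(G)$. Thus $P$ has nonzero $L^2$-Betti numbers in infinitely many degrees.

Suppose, finally, that $F\leq P$. Recall from \cite{CFP} that $F$ has no non-abelian free subgroup, and that $[F,F]$ is perfect and contains a copy of $F$. By the first fact, $F$ fixes a vertex or an end of the tree, or preserves a line \cite{PV}. In each case, every element of the perfect group $[F,F]$ fixes a vertex. A finitely generated group acting on a tree in this way has a global fixed point \cite[\S I.6.5]{Serre}. So a copy of $F$ lies in a conjugate of $G$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rf}]
Let $S$ be a residually finite group with finite generating set $Z$. Choose finite quotients $S_1,S_2,\dots$ of $S$ whose kernels intersect trivially. Write $\F=\F(X\sqcup Z)$.

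For a normal subgroup $N$ of $\F$, the group $(\F/N)\times S_k$ is generated by $X\sqcup Z$ in the first factor and a second copy of $Z$ in the second. Apply Theorem \ref{key} to this generating set. Define an epimorphism
$$\F\to\Theta((\F/N)\times S_k)$$
by sending each element of $X$ to itself and each $z\in Z$ to $\iota(z,z)$. Let $\theta_k(N)$ be its kernel. The map $\theta_k$ preserves inclusions. By Theorem \ref{key}(iv), it also commutes with intersections of descending sequences.

For fixed $k$, the subgroups $\theta_k\theta_{k+1}\cdots\theta_l(\F)$ descend as $l$ increases. Let $M_k$ be their intersection, and put $G_k=\F/M_k$. Then $M_k=\theta_k(M_{k+1})$, so
$$G_k\cong\Theta(G_{k+1}\times S_k).$$
All the $G_k$ are finitely generated. If they are all of type $\FP_n$, then they are all of type $\FP_{n+1}$ by Theorem \ref{key}(iii). Hence they are of type $\FP_\infty$. By Theorem \ref{key}(v), each group $\F/\theta_1\cdots\theta_l(\F)$ is residually finite, and therefore so is $G_1$.

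Since $\iota$ is injective, a word in $Z$ lies in $\theta_k(N)$ exactly when it lies in $N$ and is trivial in $S_k$. So it lies in $M_1$ exactly when it is trivial in every $S_k$, that is, trivial in $S$. Thus $Z$ generates a copy of $S$ in $G_1$, which proves the first assertion.

For the second, take $S=1$ and $Z=\emptyset$. Then $\theta_k$ does not depend on $k$, so neither does $G_k$, and $G_1\cong\Theta(G_1)$. The group $G_1$ embeds in the product of the groups $\Theta^l(1)$, which are torsion-free by Theorem \ref{key}(ii). So $G_1$ is torsion-free, and Lemma \ref{fix} completes the proof.
\end{proof}

\end{document}
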